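\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ceff}{c_{\mathrm{eff}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathcal H}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}

\title[Rationality of the effective central charge]{Rationality of the Effective Central Charge of Unitary Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

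\begin{abstract}
Let $V$ be a unitary subalgebra of a strongly finitely generated simple unitary vertex operator algebra. We prove that the effective central charge of $V$ is a rational number. More precisely, $V$ embeds in an algebra of the same growth which is the tensor product of a Heisenberg algebra with background charge and a strongly rational unitary vertex operator algebra. As an application, we classify the non-rational such $V$ of effective central charge less than $3/2$.
\end{abstract}

\maketitle

\section{Introduction}

The size of a vertex operator algebra (VOA) $V$ is measured by its effective central charge
\begin{equation}\label{eq:ceff}
\ceff(V)=\lim_{\beta\downarrow0}\frac{6\beta}{\pi^2}\log\chi_V(\beta),\qquad \chi_V(\beta)=\sum_n e^{-\beta n}\dim V_n .
\end{equation}
For a strongly rational VOA, modular invariance computes this number and shows that it is rational \cite{AM,Zhu,DLM}. Outside the rational case there is no modular invariance to appeal to. The ordinary central charge $c$ of a unitary VOA can then be irrational, as it is for most Virasoro algebras $L(c,0)$ and for the cosets of irrational conformal field theory \cite{HKOC}. Moreover, $c$ no longer determines the growth.

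At $c=1$ the picture is now complete. Xu proved that the icosahedral orbifold $V_{L_2}^{A_5}$ is strongly rational \cite{Xu1}, a result since extended to all finite orbifolds \cite{Riesen}, and the classification followed \cite{CGG,GR,Xu2}. Each algebra on the resulting list lies in a rank-one lattice VOA of the same growth. The same is true of the non-rational algebras $L(1,0)$, $M(1)^+$ and $M(1)$. These arguments rest on the degenerate Virasoro modules at $c=1$, which have no counterpart at a general central charge.

We show that one feature of this picture holds at every central charge: \emph{a unitary VOA lies in a strongly rational one of the same growth, and a background charge accounts for the whole difference between $c$ and $\ceff$}. Free field realizations of this type were known for particular families, notably for the Virasoro algebra \cite{BS}. Here they are constructed from unitarity and an energy bound, which we call \emph{temperedness} (Definition~\ref{def:tempered}). This bound holds for every strongly finitely generated unitary VOA and for all its unitary subalgebras, hence for all its cosets and compact orbifolds.

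The construction starts from a translation-invariant state on the real line. Modular theory supplies an action of the $ax+b$ group, and we prove that each field splits under this action into finitely many homogeneous fields. The top components form a copy of $V$. The stress tensor also has a component $J$ of weight one. Together, $V$ and $J$ generate a new unitary VOA $W$.

We apply the construction to two states. The first is a ground state built from $V/C_2(V)$. It gives $J\ne0$, so that a free boson splits off, and iteration ends with a $C_2$-cofinite algebra. The second is the high-temperature limit of the Gibbs states. It gives $c(W)\le\ceff(V)$, which forces equality of the growth rates.

Several ingredients come from earlier work. Dong, Ren, Xu and Zhu use $V/C_2(V)$ to produce functionals of large energy \cite{DRXZ}, and their theorem ends our induction. An algebraic relative of $W$, attached to a point of the associated variety, appears in \cite{DGRZ}. Recovering conformal symmetry from half-line algebras is due to \cite{Bo,Wi,GLW}, and to \cite{BY,CLTW} for thermal states. Dominating a field by a local stress tensor is an idea of Carpi, Tanimoto and Weiner \cite{CTW}.

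Let $M_r(1)$ denote the unitary Heisenberg VOA of rank $r$.

\begin{thm}\label{thm:main}
Let $V$ be a unitary subalgebra of a strongly finitely generated simple unitary VOA or, more generally, a tempered simple unitary VOA. Then there are an integer $r\ge0$, a strongly rational unitary VOA $B$, a vector $Q\in M_r(1)_1$, and an embedding of graded vertex algebras
\[
\iota:V\longrightarrow M_r(1)\otimes B,\qquad \iota(\omega)=\omega^{M_r(1)\otimes B}+L_{-1}Q,
\]
commuting with the PCT involutions, with the following properties. The limit \eqref{eq:ceff} exists, and
\[
\ceff(V)=r+c(B)\in\Q,\qquad c(V)=\ceff(V)+12\|Q\|^2 .
\]
\end{thm}

\begin{cor}\label{cor:values}
The effective central charges of such algebras $V$ are exactly the central charges of the strongly rational unitary VOAs. If $\ceff(V)=c(V)$, then $V$ is a unitary conformal subalgebra of a strongly rational unitary VOA.
\end{cor}

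\begin{cor}\label{cor:small}
If $V$ is as in Theorem~\ref{thm:main} and $\ceff(V)<3/2$, then $V$ is strongly rational, or it is isomorphic to $M(1)$, $M(1)^+$, or $L(c,0)$ with $c\ge1$.
\end{cor}

Section~\ref{sec:prelim} fixes notation and states the results we quote. Sections~\ref{sec:global} and~\ref{sec:local} prove global and local energy bounds. The two states are built in Section~\ref{sec:states}. Sections~\ref{sec:modular} and~\ref{sec:components} decompose the fields, and Section~\ref{sec:W} constructs $W$. The theorem and its corollaries are proved in Section~\ref{sec:completion}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Unitary vertex operator algebras}

We write $Y(a,z)=\sum a_{(j)}z^{-j-1}=\sum a_mz^{-m-\wt a}$ and $T=L_{-1}$. The letter $C$ denotes constants that may change from line to line.

By a \emph{unitary conformal vertex algebra} we mean a conformal vertex algebra $V=\bigoplus_{n\ge0}V_n$ of countable dimension, with $V_0=\C\one$, together with an antilinear involution $\theta$ and a normalized invariant bilinear form for which $(a|b)=(\theta a,b)$ is positive definite. Such an algebra is simple. It is a \emph{unitary VOA} if all $V_n$ are finite-dimensional; see \cite{CKLW}. Vectors fixed by $\theta$ are called \emph{real}. For quasi-primary $a\in V_d$ we have $(a|a)\one=(-1)^d(\theta a)_{(2d-1)}a$.

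Let $\Pi_n$ be the projection onto $V_{\le n}$, and put $N_n(a)=\|\Pi_nY(a,1)\Pi_n\|$ for $n\ge1$.

\begin{defi}\label{def:tempered}
$V$ is \emph{tempered} if $N_n(a)=O(n^{\wt a})$ for every homogeneous $a\in V$.
\end{defi}

Unitary subalgebras of tempered algebras are clearly tempered.

Put $\mathfrak z(V)=\{x\in V_1\mid x_{(0)}=0\}$. A nonzero real vector in $\mathfrak z(V)$ generates a Heisenberg algebra with vanishing zero mode, which splits off as a tensor factor of $V$.

\begin{defi}
Let $V,W$ be unitary VOAs, and let $\iota:V\to W$ be a homomorphism of graded vertex algebras commuting with $\theta$. Suppose that $\iota(\omega)=\omega^W+TQ$ with $Q\in\mathfrak z(W)$ real, and that $\iota(V)$ and $\mathfrak z(W)$ generate $W$. Then $\iota$ is a \emph{current extension}. It is a \emph{realization} if moreover $W=M_r(1)\otimes B$ with $B$ unitary and $C_2$-cofinite.
\end{defi}

For a current extension, computing $\iota(\omega)_{(3)}\iota(\omega)$ gives
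\begin{equation}\label{eq:charge}
c(V)=c(W)+12\|Q\|^2 .
\end{equation}

\begin{lem}\label{lem:compose}
A composite of current extensions is a current extension.
\end{lem}

\begin{proof}
It suffices to see that $\iota(\mathfrak z(V))\subset\mathfrak z(W)$. For $x\in\mathfrak z(V)$, the derivation $\iota(x)_{(0)}$ kills $\iota(V)$. It kills $\mathfrak z(W)$ by skew symmetry, so it vanishes.
\end{proof}

\subsection{Fields on a circle}

Let $V$ be tempered. On the circle $\R/\ell\Z$ put $\epsilon=2\pi/\ell$ and $H=\epsilon L_0$. Zhu's change of variable \cite{Zhu} is a linear map $a\mapsto\tilde a$ with $\tilde a-a$ of lower weight. For $a\in V_d$ and smooth $f$ set
\[
a(f)=(i\epsilon)^d\sum_m\tilde a_m\int_0^\ell f(x)e^{-im\epsilon x}\,dx .
\]
These operators preserve the smooth vectors of $L_0$. For every $\ell$ they satisfy
\begin{equation}\label{eq:fields}
\begin{gathered}
a(f)^*\supset(\theta a)(\bar f),\qquad \one(f)=\textstyle\int f,\qquad (Ta)(f)=-a(f'),\\
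[a(f),b(g)]=2\pi i\sum_{j\ge0}\frac1{j!}(a_{(j)}b)(f^{(j)}g).
\end{gathered}
\end{equation}
Put $\Theta(g)=-\omega(g)/2\pi$, so that $\Theta(1)=H-\epsilon c/24$.

An orientation-preserving diffeomorphism $\gamma$ between two circles is implemented by a unitary $u(\gamma)$ preserving the smooth vectors \cite{GW}. For real $g$, the unitaries $e^{it\Theta(g)}$ implement the flow of $g\partial_x$. Integrating \eqref{eq:fields} along flows, as in \cite[Section~6]{CKLW}, gives the usual transformation law
\begin{equation}\label{eq:transform}
u(\gamma)a(f)u(\gamma)^*=\sum_ka^k(f_k).
\end{equation}
Here the $a^k$ are finitely many homogeneous vectors of weight at most $\wt a$ depending only on $a$, and $f_k\circ\gamma$ is $f$ times a real polynomial in $1/\gamma',\gamma',\gamma'',\dots$. In particular, with $h=1/\gamma'$,
\begin{equation}\label{eq:schwarz}
u(\gamma)^*\Theta(1)u(\gamma)=\Theta(h)+s(h),\qquad s(h)=\frac c{48\pi}\int\frac{h'^2}h .
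\end{equation}

\subsection{Three results used below}

\begin{thm}[{\cite[Theorem~1 and Proposition~3]{DRXZ}}]\label{thm:DRXZ}
A $C_2$-cofinite simple unitary VOA $B$ is rational, and its irreducible modules other than $B$ have positive conformal weight.
\end{thm}

Thus $B$ is strongly rational, and $c(B)\in\Q$ by \cite{DLM}. Write $\underline c(V)$ and $\overline c(V)$ for the lower and upper limits in \eqref{eq:ceff}. Modular invariance \cite{Zhu} gives $\overline c(B)\le c(B)$. Hence every realization satisfies
\begin{equation}\label{eq:upper}
\overline c(V)\le r+c(B)\le c(V).
\end{equation}

\begin{thm}[Henriques--Tener \cite{HT}]\label{thm:HT}
The finite-energy vectors in the vacuum space of an irreducible diffeomorphism covariant conformal net form a unitary VOA. In particular, the eigenspaces of $L_0$ are finite-dimensional.
\end{thm}

\begin{thm}[Borchers \cite{Bo}, Wiesbrock \cite{Wi}, Araki--Zsid\'o \cite{AZ}]\label{thm:BW}
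Let $\mathcal N_0$ be a von Neumann algebra with cyclic separating vector $\Omega$, modular operator $\Delta$ and modular conjugation $\mathcal J$. Put $D(\lambda)=\Delta^{-i\log\lambda/2\pi}$.
\begin{enumerate}
\item Suppose that $U(s)=e^{isP}$ satisfies $P\ge0$, $P\Omega=0$, and $U(s)\mathcal N_0U(-s)\subset\mathcal N_0$ for $s\ge0$. Then $D(\lambda)U(s)D(\lambda)^*=U(\lambda s)$ and $\mathcal JU(s)\mathcal J=U(-s)$.
\item Suppose that $\Omega$ is cyclic for $\mathcal N_1\subset\mathcal N_0$, and $D(\lambda)\mathcal N_1D(\lambda)^*\subset\mathcal N_1$ for $\lambda\ge1$. Then there is a group $U$ as in {\rm(1)} with $U(1)\mathcal N_0U(-1)=\mathcal N_1$.
\end{enumerate}
\end{thm}

\section{Energy bounds from strong finite generation}\label{sec:global}

By rotation covariance, if $c_m$ are the Fourier coefficients of a function $f$ on the unit circle, then
\begin{equation}\label{eq:L1}
\Bigl\|\Pi_n\sum c_ma_m\Pi_n\Bigr\|\le\|f\|_{L^1}N_n(a).
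\end{equation}

\begin{lem}[Products]\label{lem:products}
For homogeneous $a,b$ and $j\in\Z$, we have
\[
N_n(a_{(j)}b)\le Cn^{-j-1}N_{Cn}(a)N_{Cn}(b).
\]
Hence temperedness may be checked on any homogeneous generating set.
\end{lem}

\begin{proof}
Choose a locality order $p\ge\max(0,j+1)$. Then $(z-1)^p\Pi_nY(a,z)Y(b,1)\Pi_n$ is a Laurent polynomial $\sum_{|m|\le Cn}F_mz^m$, and
\[
\Pi_nY(a_{(j)}b,1)\Pi_n=\sum_m\binom m{p-j-1}\chi(m/n)F_m
\]
for a fixed smooth cutoff $\chi$ equal to $1$ on $[-C,C]$. Summing by parts $p$ times, we obtain $\Pi_n\sum c_ma_m\,Y(b,1)\Pi_n$. Here $c_m=0$ for $|m|>Cn$, and the $k$-th differences of $(c_m)$ are $O(n^{-j-1-k})$. The function with these Fourier coefficients has $L^1$-norm $O(n^{-j-1})$. Insert $\Pi_{Cn}$ between the two factors and apply \eqref{eq:L1}.
\end{proof}

The next observation goes back to Buchholz \cite{Bu}.

\begin{lem}\label{lem:lowering}
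Let $0=\mathcal F_0\subset\dots\subset\mathcal F_s$ be subspaces of $V$, and let $A$ be an operator with an adjoint such that $A\mathcal F_k\subset\mathcal F_{k-1}$. If the form $[A,A^*]$ is bounded by $b$ on $\mathcal F_s$, then $A$ and $A^*$ have norm at most $\sqrt{sb}$ on $\mathcal F_s$.
\end{lem}

\begin{proof}
We have $\|A|_{\mathcal F_k}\|\le\|A^*|_{\mathcal F_{k-1}}\|$ and $\|A^*|_{\mathcal F_k}\|^2\le\|A|_{\mathcal F_k}\|^2+b$.
\end{proof}

\begin{prop}\label{prop:tempered}
A strongly finitely generated unitary VOA is tempered.
\end{prop}

\begin{proof}
Since $V$ is spanned by Virasoro descendants of primary vectors, we may take as strong generators $\omega$ and finitely many real primary vectors. Let $\kappa_n$ be the maximum of $n$ and the numbers $N_n(a)^{1/\wt a}$ for these generators $a$.

\step{Step 1: a bound for one generator.}
Let $a$ be a generator of weight $d$. Skew symmetry gives $a_{(0)}a=Ta'$ with $a'\in V_{2d-2}$. Put
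\[
\Lambda_n=\sum_b n^{2d-2-\wt b}N_n(b),
\]
where $b$ runs over $\one$, $a'$ and the $a_{(j)}a$ with $j\ge1$. We claim that
\begin{equation}\label{eq:generator}
N_n(a)\le Cn\Lambda_n^{1/2}.
\end{equation}

Let $A=\sum_{k\le m<2k}a_m$ with $1\le k\le n$. By the commutator formula, $[A,A^*]$ is a sum over $j\ge0$ of the fields of $a_{(j)}a$, smeared with products of two trigonometric polynomials. By Cauchy--Schwarz the $j$-th product has $L^1$-norm $O(k^{j+1})$. For $j=0$ we integrate by parts and obtain the field of $a'$, smeared with a function of $L^1$-norm $O(k^2)$. Thus $\|\Pi_n[A,A^*]\Pi_n\|\le Ck^2\Lambda_n$, and Lemma~\ref{lem:lowering} gives $\|A\Pi_n\|^2\le Cnk\Lambda_n$. Summing over $k=1,2,4,\dots$ and taking adjoints bounds the contribution of all nonzero modes as in \eqref{eq:generator}.

The same lemma gives $\|a_{\pm n}\Pi_n\|^2\le Cn\Lambda_n$ and $\|L_{\pm n}\Pi_n\|^2\le Cn^3$. For primary $a$, the identity $[L_n,a_{-n}]=dn\,a_0$ now bounds the zero mode. For $a=\omega$ that bound is immediate. This proves \eqref{eq:generator}.

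\step{Step 2: a polynomial bound.}
For $j\ge1$, expand a mode of $a_{(-j)}b$ by the iterate formula. In each product where a raising mode of $a$ stands on the right, commute it to the left. After compression by $\Pi_n$, all intermediate weights are then at most $n$. Hence
\[
N_n(a_{(-j)}b)\le Cn^C\Bigl(N_n(a)N_n(b)+\sum_{k\ge0}N_n(a_{(k)}b)\Bigr).
\]
Induction on weight gives $N_n(v)\le Cn^C\kappa_n^{\wt v}$ for each homogeneous $v$. By \eqref{eq:generator}, each generator satisfies $N_n(a)\le Cn^C\kappa_n^{d-1}$. Therefore $\kappa_n\le Cn^C$.

\step{Step 3: the sharp bound.}
Lemma~\ref{lem:products} gives $N_n(v)\le C\kappa_{Cn}^{\wt v}$, so \eqref{eq:generator} gives $N_n(a)\le Cn\kappa_{Cn}^{d-1}$. Put $r_n=\kappa_n/n\ge1$. Then $r_n\le Cr_{Cn}^{\alpha}$ for a fixed $\alpha<1$. Iterating, we find $r_n\le C^{1/(1-\alpha)}(r_{C^kn})^{\alpha^k}$. By Step~2 the last factor tends to $1$ as $k\to\infty$. Thus $r_n$ is bounded, and Lemma~\ref{lem:products} completes the proof.
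\end{proof}

\section{Local energy bounds}\label{sec:local}

In this section $V$ is a tempered unitary conformal vertex algebra. A function in $C_c^\infty(\R)$ is regarded as a function on every sufficiently long circle.

\begin{lem}\label{lem:local}
For each $a\in V$ there is an integer $m$ with the following property. If $0\le G\in C_c^\infty(\R)$ and $\Sigma\subset\{G>0\}$ is compact, then
\begin{equation}\label{eq:local}
\|a(f)\xi\|\le C\|f\|_{C^m}\|(1+|\Theta(G)|)^m\xi\|
\end{equation}
for $\supp f\subset\Sigma$ and smooth $\xi$. Moreover, $\Theta(G)\ge-C$, and for real $f$ supported in $\Sigma$,
\begin{equation}\label{eq:localform}
\pm\Theta(f)\le C\|f\|_{C^2}(\Theta(G)+C).
\end{equation}
The constants do not depend on $\ell$.
\end{lem}

\begin{proof}
Let $a\in V_d$, and consider circles whose length is bounded below. By temperedness, the pointlike field $a(x)$, compressed to $\{H\le E\}$, has norm at most $C(1+E)^d$. A dyadic decomposition shows that $(1+H)^{-d-1}a(x)(1+H)^{-d-1}$ is uniformly bounded. Since $[H,a(f)]=ia(f')$, it follows that
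\begin{equation}\label{eq:Hbound}
\|a(f)\xi\|\le C\sum_{k\le d+1}\|f^{(k)}\|_{L^1}\,\|(1+H)^{2d+2}\xi\|.
\end{equation}

For $0<\delta\le1$, let $\gamma'=1/(G+\delta)$. The length of the image circle is at least $\int_{\supp G}dx/(G+1)$. The functions $f_k$ in \eqref{eq:transform} are controlled uniformly in $\delta$, because $G$ is bounded below on $\Sigma$. Also $G'^2\le2\|G''\|_\infty G$, so that $s(G+\delta)\le C|\supp G|\,\|G''\|_\infty$. Apply \eqref{eq:Hbound} on the image circle, use \eqref{eq:schwarz}, and let $\delta\to0$. This gives \eqref{eq:local}.

In the same way, $H\ge0$ gives $\Theta(G)\ge-C|\supp G|\,\|G''\|_\infty$. Applying this to $G\pm f$, for $f$ of small $C^2$-norm, proves \eqref{eq:localform}.
\end{proof}

Let $\varphi$ have Fourier transform in $C_c^\infty(\R)$, and let $\varphi(0)=1$. The operators
\begin{equation}\label{eq:X}
X=a(f)\varphi(\Theta(G)),\qquad \supp f\subset\{G>0\},
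\end{equation}
are bounded uniformly in $\ell$. They and their adjoints preserve the smooth vectors.

For an open interval $I$, let $\mathfrak B(I)$ be the $*$-algebra generated by the operators \eqref{eq:X} and the unitaries $e^{i\Theta(g)}$, with $G$ and $g$ supported in $I$. By \eqref{eq:fields} and \eqref{eq:transform}, algebras of disjoint intervals commute. Replacing $\varphi$ by $\varphi(\cdot/k)$ gives operators $X_k$ with
\begin{equation}\label{eq:approx}
X_k\xi\to a(f)\xi,\qquad X_k^*\xi\to a(f)^*\xi\qquad(\xi\in\Dom|\Theta(G)|^m).
\end{equation}

\begin{cor}\label{cor:finite}
The weight spaces of $V$ are finite-dimensional.
\end{cor}

\begin{proof}
On a fixed circle, the net $I\mapsto\mathfrak B(I)''$ is local. It is diffeomorphism covariant by \eqref{eq:transform}. The vacuum is unique, and it is cyclic by \eqref{eq:approx}. Apply Theorem~\ref{thm:HT}.
\end{proof}

\section{Two states on the real line}\label{sec:states}

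In Sections~\ref{sec:states}--\ref{sec:W}, $V$ is a tempered unitary VOA. We treat two cases in parallel. Each provides unit vectors $\phi_n$ on a sequence of circles with $\epsilon=\epsilon_n\to0$.

\step{Case G (ground state).}
Assume that $V$ is not $C_2$-cofinite. For infinitely many $n$ there is a unit vector $\phi_n\in V_n$ orthogonal to $C_2(V)$. Take $\epsilon=n^{-1/2}$.

\step{Case T (thermal state).}
Assume that $\overline c(V)<\infty$. There is a sequence $\beta_n\to0$ along which $-\beta^2(\log\chi_V)'(\beta)$ has a limit at most $\pi^2\underline c(V)/6$; otherwise integration would contradict the definition of $\underline c(V)$. Take $\epsilon=\beta_n/2\pi$ and $\phi_n=\chi_V(\beta_n)^{-1/2}e^{-\pi H}$. This is a unit vector in the space of Hilbert--Schmidt operators, on which the fields act from the left.

\smallskip
In both cases $\langle\phi_n,\Theta(g)\phi_n\rangle\to e_0\int g$, where
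\begin{equation}\label{eq:density}
e_0=\frac1{2\pi}\quad\text{in Case G},\qquad e_0\le\frac{\underline c(V)}{48\pi}\quad\text{in Case T}.
\end{equation}

\subsection{Existence of the limit}

Call a sequence $(\xi_n)$ \emph{moderate} if, for every $k$, the norms $\|\Theta(g_1)\cdots\Theta(g_k)\xi_n\|$ are bounded uniformly for large $n$ and for $g_1,\dots,g_k$ in any bounded subset of $C_c^\infty(\R)$.

\begin{lem}
The sequence $(\phi_n)$ is moderate.
\end{lem}

\begin{proof}
It suffices to bound the expectations of products of operators $\Theta(g)$. We use induction on the number of factors.

In Case G, consider sums of a bounded constant and $\sum c_mL_m$, where $|c_m|\le C_p\epsilon^2(1+\epsilon|m|)^{-p}$ for all $p$. This class contains the $\Theta(g)$ and is closed under commutators. Since $L_{-m}V\subset C_2(V)$ for $m\ge3$, we have $L_m\phi_n=0$ for $m\ge3$. Move the parts with $m\ge3$ to the right and those with $m\le-3$ to the left. Apart from shorter products, only modes with $|m|\le2$ remain. On the relevant weight spaces these have norm $O(n)=O(\epsilon^{-2})$, as required.

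In Case T, put $F_X(z)=\tr(Xe^{-(2\pi+\epsilon z)H})/\chi_V(\beta_n)$. We show that $F_X$ is bounded on compact subsets of $\C$, uniformly for large $n$, for each product $X$. For $X=1$ this holds because $\log\chi_V$ is convex and $O(1/\beta)$, so that its derivative is $O(1/\beta^2)$. Cyclicity of the trace gives Zhu's recursion
\[
F_{\Theta(g)X}=-\frac{\int g}{2\pi}\Bigl(\partial_z+\frac{c\epsilon^2}{24}\Bigr)F_X+F_{[\Theta(\tilde g),X]}.
\]
Here $\tilde g$ has mean zero and arises from $g$ through the Fourier multiplier $(1-e^{-(2\pi+\epsilon z)p})^{-1}$, $p\in\epsilon\Z\setminus\{0\}$. This multiplier is the sum of $((2\pi+\epsilon z)p)^{-1}$, which produces a primitive, and a bounded function. Hence $\tilde g$ and all its derivatives are bounded uniformly in $n$. The commutator is therefore a sum of shorter products, with test functions in a bounded subset of $C_c^\infty(\R)$. Cauchy's estimate handles the first term.
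\end{proof}

Let $\mathfrak B=\mathfrak B(\R)$, and let $\mathfrak A$ be generated by $\mathfrak B$ and the fields $a(f)$ with $f\in C_c^\infty(\R)$. We view their elements as sequences of operators indexed by $n$. The fields preserve moderate sequences, by \eqref{eq:fields} and \eqref{eq:local}. So does $e^{it\Theta(g)}$, uniformly for bounded $t$, by \eqref{eq:transform}. Hence so do all $A\in\mathfrak A$ and, by \eqref{eq:schwarz}, their iterated commutators with $H$.

Taking limits of scalar products along a free ultrafilter, we obtain a representation of $\mathfrak A$ on a pre-Hilbert space $\mathcal D=\mathfrak A\Omega$. Its completion $\HH$ is separable, since $A\Omega$ depends continuously on the functions entering $A$. Translations of the test functions are implemented by a unitary group $e^{itK}$ which fixes $\Omega$, and $\mathcal D\subset\Dom K$.

The domain $\mathcal D$ is invariant under $e^{it\Theta(G)}$, so it is a core for all powers of $\Theta(G)$. Consequently \eqref{eq:fields}, Lemma~\ref{lem:local} and \eqref{eq:approx} hold in $\HH$, and $\mathfrak B\Omega$ is dense. We extend $a(f)$ to $\Dom|\Theta(G)|^m$ by continuity, and put $\mathcal M(I)=\mathfrak B(I)''$.

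\subsection{The spectral condition}

\begin{prop}\label{prop:spectral}
In Case G we have $K\ge0$. In Case T the vector $\Omega$ is separating for $\mathcal M(\R)$, with modular operator $e^{-2\pi K}$. In both cases $\Omega$ is cyclic for $\mathcal M(I)$ whenever $I$ is a half-line.
\end{prop}

\begin{proof}
In Case T, the KMS condition on the bounded algebra $\mathfrak B$ passes to the limit, which gives the second assertion. The third follows from the first two by the Reeh--Schlieder argument: for $A\in\mathfrak B$ and $\eta\perp\mathcal M(I)\Omega$, the function $\langle\eta,e^{itK}A\Omega\rangle$ extends analytically to a strip and vanishes on a half-line. It remains to prove that $K\ge0$ in Case G.

\step{Step 1: an almost conserved grading.}
Li's decreasing filtration \cite{Li05} satisfies $F^0=V$, $F^1=C_2(V)$ and $a_{(j)}F^s\subset F^{s-j-1}$. It is finite on each $V_n$. Let $S$ act as $s$ on $F^s\ominus F^{s+1}$, and put $R=L_0-S$.

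For $a\in V_d$, the adjoint of $a_m$ is a combination of modes $b_{-m}$ with $\wt b\le d$. Applying the filtration property to $a_m$ and to its adjoint, we see that $a_m$ changes the eigenvalue of $R$ by at most $d$. Also $R\phi_n=n\phi_n$ and $L_0\ge R$.

Let $E_\delta$ be the spectral projection onto $\{R<n-\delta/\epsilon\}$. The operator $K$ is the limit of $\epsilon(L_0-n)$, so it suffices to prove that
\begin{equation}\label{eq:good}
\|E_\delta\xi_n\|=O(\epsilon^p)\qquad\text{for all }\delta>0\text{ and all }p,
\end{equation}
whenever $\xi_n=A\phi_n$ with $A\in\mathfrak A$. All moments of $\epsilon(L_0-n)$ in $\xi_n$ are bounded. Fields preserve \eqref{eq:good}, since they change $R$ by a bounded amount and satisfy \eqref{eq:Hbound}. We must show that $e^{it\Theta(g)}$ does so too, uniformly for bounded $t$.

\step{Step 2: the flows.}
Let $\mathcal F$ be the subspace on which $S\le\sigma=2\epsilon^{-5/4}$ and $L_0\le2n$. For $m\ge3$, the operator $L_m$ lowers $S$ by at least $m-2$. Lemma~\ref{lem:lowering} gives
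\[
\|L_{\pm m}|_{\mathcal F}\|^2\le C(1+\sigma/m)(mn+m^3).
\]
Summing over $m$, we get $\|\Theta(g)|_{\mathcal F}\|\le C\epsilon\sqrt{\sigma n}\le C\epsilon^{-5/8}$. Since $\mathcal F$ is $R$-invariant, the five $R$-homogeneous components of $\Theta(g)$ obey the same bound.

Let $\chi$ be a function of $R$ with Lipschitz constant $O(\epsilon)$ and $E_\delta\le\chi\le E_{2\delta/3}$. Put $\xi^t=e^{it\Theta(g)}\xi_n$. The part of $\xi^t$ with $L_0>n+\epsilon^{-5/4}$ is $O(\epsilon^p)$ for all $p$, in the graph norm of any power of $L_0$. The commutator $[\chi,\Theta(g)]$ vanishes unless $R\ge n-\delta/\epsilon-2$, and the corresponding part of the remainder lies in $\mathcal F$. Therefore
\[
\|[\chi,\Theta(g)]\xi^t\|\le C\epsilon^{3/8}\|E_{\delta/2}\xi^t\|+O(\epsilon^p).
\]
For $t$ in a bounded interval around $0$, Duhamel's formula gives
\[
\sup_t\|E_\delta\xi^t\|\le C\epsilon^{3/8}\sup_t\|E_{\delta/2}\xi^t\|+O(\epsilon^p).
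\]
Iteration proves \eqref{eq:good} for $\xi^t$.
\end{proof}

\section{Modular translations and the stress tensor}\label{sec:modular}

\subsection{The \texorpdfstring{$ax+b$}{ax+b} group}

In Case G, put $y=x$, $\rho(y)=1$, $\mathcal N_0=\mathcal M(0,\infty)$ and $P=K$.

In Case T, put $y=e^x$, $\rho(y)=1/y$, $\mathcal N_0=\mathcal M(\R)$ and $\mathcal N_1=\mathcal M(0,\infty)$. Here $D(\lambda)=\lambda^{iK}$, and $P$ is supplied by Theorem~\ref{thm:BW}(2).

In both cases Theorem~\ref{thm:BW}(1) applies. Set $\mathcal N_y=U(y)\mathcal N_0U(-y)$ for $y\in\R$. Then $\mathcal N_{y(x)}=\mathcal M(x,\infty)$.

The algebra $\mathcal Z=\bigcap_y\mathcal N_y$ commutes with $\mathfrak B$, so it is central in $\mathcal N_0$ and in $\mathcal N_1$. It therefore commutes with their modular groups, and hence with $U$ and $D$. For $A\in\mathcal N_0$, the weak limit points of the Ces\`aro means of $U(s)AU(-s)$ lie in $\mathcal Z$. Thus $\ker P=\overline{\mathcal Z\Omega}$.

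The $ax+b$ group has a unique irreducible representation with $P>0$. Hence
\begin{equation}\label{eq:model}
(\ker P)^\perp=L^2(\R_+,dk/k;\mathcal K),\qquad P=k,\qquad (D(\lambda)\psi)(k)=\psi(\lambda k),
\end{equation}
for a Hilbert space $\mathcal K$. In particular $\ker K=\ker P$. The operator $\mathcal J$ acts pointwise through a conjugation of $\mathcal K$, whose fixed space we denote by $\mathcal K_\R$.

The component of $\Theta(g)\Omega$ in $\ker K$ equals $(\int g)\mathbf e\Omega$, where $\mathbf e$ is a real function on the spectrum of $\mathcal Z$ with mean $e_0$. Cutting down by a projection in $\mathcal Z$ and renormalizing $\Omega$ preserves all the structure obtained so far. By \eqref{eq:density}, we may thus assume that $\mathbf e$ is bounded and that
\begin{equation}\label{eq:e}
\mathbf e>0\quad\text{in Case G},\qquad \mathbf e\le\underline c(V)/48\pi\quad\text{in Case T}.
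\end{equation}

\subsection{A linear bound}

\begin{prop}\label{prop:linear}
Let $0\le G\in C_c^\infty(\R)$. Then $\Theta(G)\le C(P+1)$ as closed forms, and $\Dom P^{1/2}$ is a form core for $\Theta(G)$.
\end{prop}

\begin{proof}
Conjugation by $e^{itK}$ at most rescales $P$. We may therefore assume that $G\le\frac12$ and $\supp G\subset(-\infty,0)$.

\step{Step 1: a family of diffeomorphisms.}
Fix $0\le v\in C_c^\infty(\R)$ with $\int v=1$, and put $v_L(x)=L^{-1}\int_L^{2L}v(x+t)\,dt$. For large $L$, choose $\alpha_L$ so that $h_L=1-G+\alpha_Lv_L$ satisfies $\int(1/h_L-1)=0$. The numbers $\alpha_L$ and $s(h_L)$ are bounded.

The diffeomorphism with derivative $1/h_L$ that is the identity near $+\infty$ is compactly supported in $(-\infty,0)$. The group of such diffeomorphisms is simple, so it is generated by flows. By \eqref{eq:schwarz}, there is a unitary $u\in\mathfrak B(-\infty,0)$ with
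\[
u^*Ku=K-\Theta(G)+\alpha_L\Theta(v_L)+s(h_L)\qquad\text{on }\mathcal D .
\]
The mean ergodic theorem gives $\Theta(v_L)\Omega\to\mathbf e\Omega$. By locality, $\Theta(v_L)\xi\to\mathbf e\xi$ for all $\xi\in\mathfrak B\Omega$.

In Case G we have $u^*Ku\ge0$. Letting $L\to\infty$ gives $\Theta(G)\le P+C$ on $\mathfrak B\Omega$. This domain is a core for both operators, so Case G is finished.

\step{Step 2: the inequality in Case T.}
Let $\Delta_1=e^{-2\pi K_1}$ be the modular operator of $\mathcal N_1$. Then $K_1=U(1)KU(-1)$, which equals $K-P$ on $\Dom K\cap\Dom P$. Since $u\in\mathcal N_0\cap\mathcal N_1'$, for $A\in\mathcal N_1$ we have
\[
\|\Delta^{1/2}uA\Omega\|=\|A^*u^*\Omega\|=\|A^*\Omega\|=\|\Delta_1^{1/2}A\Omega\|.
\]
The L\"owner--Heinz inequality gives $\|\Delta^su\xi\|\le\|\Delta_1^s\xi\|$ for $0\le s\le\frac12$. Differentiate at $s=0$ and let $L\to\infty$. For $\xi\in\mathfrak B(0,\infty)\Omega$ we obtain
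\begin{equation}\label{eq:modineq}
\langle\xi,\Theta(G)\xi\rangle+\langle\xi,K_1\xi\rangle\le\langle\xi,K\xi\rangle+C\|\xi\|^2 .
\end{equation}

Give $\mathcal E=\Dom\Delta_1^{1/2}\cap\Dom K$ the joint graph norm. The space $\mathfrak B(0,\infty)\Omega$ is a core for $\Delta_1^{1/2}$. For $t\ge0$, the operators $e^{itK}$ preserve it and form a strongly continuous isometric semigroup for the graph norm of $\Delta_1^{1/2}$. Smoothing by this semigroup shows that $\mathfrak B(0,\infty)\Omega$ is dense in $\mathcal E$. The left side of \eqref{eq:modineq} is lower semicontinuous on $\mathcal E$, so the inequality holds on $\mathcal E$.

For $\xi\in\mathfrak B(0,\infty)\Omega$ and $\delta>0$ put
\[
\xi_\delta=(1-i\delta P)^{-1}\xi=\int_0^\infty e^{-s}U(\delta s)\xi\,ds .
\]
The integral shows that $\|\Delta_1^{1/2}\xi_\delta\|\le\|\Delta_1^{1/2}\xi\|$. By \eqref{eq:model}, $\|K\xi_\delta\|\le\|K\xi\|+\|\xi\|$. Thus $\xi_\delta\in\mathcal E\cap\Dom P$, where \eqref{eq:modineq} reads $\Theta(G)\le P+C$. The vectors $\xi_1$ form a core for $P$, which proves the first assertion.

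\step{Step 3: the form core in Case T.}
The same estimates show that $\langle\xi_\delta,P\xi_\delta\rangle=\langle\xi_\delta,(K-K_1)\xi_\delta\rangle$ is bounded above as $\delta\to0$. Hence $\xi\in\Dom P^{1/2}$. Translating, we get $\mathfrak B\Omega\subset\Dom P^{1/2}$, and $\mathfrak B\Omega$ is a core for $\Theta(G)$.
\end{proof}

\section{Homogeneous components of the fields}\label{sec:components}

From now on the fields are written in the coordinate $y$, by means of \eqref{eq:transform}. They satisfy \eqref{eq:fields} on the range of $y$. In Case G they are covariant under $U(s)$. In Case T we have $D(\lambda)a(y)D(\lambda)^*=\lambda^{\wt a}a(\lambda y)$, and the stress tensor in the coordinate $x$ equals $y^2\omega(y)-c/24$.

Put $\hat f(k)=\int f(y)e^{iky}dy$.

\begin{lem}\label{lem:vector}
For real $a\in V_d$ there are $\kappa_0\in\ker P$ and $\kappa_1,\dots,\kappa_d\in\mathcal K_\R$ such that
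\begin{equation}\label{eq:vector}
a(f)\Omega=\sum_{e=0}^dw_e(\rho^{d-e}f),
\end{equation}
where $w_0(f)=\hat f(0)\kappa_0$ and $w_e(f)=(ik)^e\hat f(k)\kappa_e$ for $e\ge1$.
\end{lem}

\begin{proof}
Covariance gives the component in $\ker P$.

Let $\mathcal S_y$ be the closure of $(\mathcal N_y)_{\rm sa}\Omega$, and let $\mathcal S_y'$ be its complement for the form $\im\langle\cdot,\cdot\rangle$. If $f$ is real and supported in $(y_1,y_2)$, then $a(f)\Omega\in\mathcal S_{y_1}\cap\mathcal S_{y_2}'$ by \eqref{eq:approx}.

For real $g\in C_c^\infty(\R)$ and $\kappa\in\mathcal K_\R$, put $\psi_g=ik\hat g(k)\kappa$. These vectors span a dense real subspace of $(\ker P)^\perp$. In the model \eqref{eq:model}, $\Delta^{1/2}$ acts by analytic continuation from $k$ to $e^{i\pi}k$. Hence $\mathcal J\Delta^{1/2}\psi_g=\psi_g$ if $\supp g\subset(0,\infty)$. Applying $\mathcal J$ and $U$, we find that $\psi_g\in\mathcal S_y$ if $\supp g>y$, and $\psi_g\in\mathcal S_y'$ if $\supp g<y$.

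The distribution $\im\langle\psi_g,a(f)\Omega\rangle$ in $(f,g)$ is therefore supported on the diagonal. Its order on compact sets is bounded independently of $\kappa$. By covariance it is a finite sum
\[
\sum_{e\ge0}c_e(\kappa)\int\rho^{d-e}fg^{(e)},
\]
where the $c_e$ are bounded real-linear functionals. The vectors $\psi_{g(\cdot/\lambda)}=D(\lambda)\psi_g$ tend weakly to zero as $\lambda\to\infty$, so $c_0=0$. Plancherel's formula gives
\[
\im\langle\psi_g,w_e(f)\rangle=\pm\pi\langle\kappa,\kappa_e\rangle\int fg^{(e)}.
\]
Thus \eqref{eq:vector} holds for suitable $\kappa_e$, with the sum running up to some finite $e$.

If $\kappa_e$ is the last nonzero coefficient and $e\ge1$, then $\im\langle a(f)\Omega,a(g)\Omega\rangle$ is a differential form of order exactly $2e-1$. By \eqref{eq:fields} its order is at most $2d-1$. Hence $e\le d$.
\end{proof}

Let $\HH^\infty=\bigcap_m\Dom P^m$, with its Fr\'echet topology.

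\begin{prop}\label{prop:components}
The operators $a(f)$ act continuously on $\HH^\infty$. For real $a\in V_d$,
\begin{equation}\label{eq:components}
a(f)=\sum_{e=0}^da^{[e]}(\rho^{d-e}f).
\end{equation}
Here the $a^{[e]}$ are mutually local Hermitian Wightman fields on $\R$ with domain $\HH^\infty$, bounded by powers of $P+1$. They are covariant under $U$ and satisfy $D(\lambda)a^{[e]}(y)D(\lambda)^*=\lambda^ea^{[e]}(\lambda y)$.
\end{prop}

\begin{proof}
\step{Step 1: interpolation.}
Suppose we know that $a(f)$ is a continuous form on $\HH^\infty$, depending continuously on $f$. Consider finite sums $F$ of conjugates of such operators by the group generated by $U$ and $D$.

Such a sum is determined by $F\Omega$. Indeed, $FA\Omega=AF\Omega$ for $A\in\mathcal N_y$ with $y$ large. The vectors $A\Omega$ that lie in $\HH^\infty$ are dense in $\HH$ and are preserved by $U(s)$ for $s\ge0$. They are therefore dense in $\HH^\infty$.

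For $t>0$ define
\begin{align*}
a_t(y)&=t^dD(t)^*a(ty)D(t),&\rho_t(y)&=t&&\text{in Case G},\\
a_t(y)&=U(t)^*a(y+t)U(t),&\rho_t(y)&=(y+t)^{-1}&&\text{in Case T}.
\end{align*}
Then \eqref{eq:vector} holds for $a_t$, with $\rho_t$ in place of $\rho$. Given a bounded interval, choose $d+1$ distinct large values of $t$. The Vandermonde matrix $(\rho_t^{d-e})$ has a smooth inverse on that interval. Hence there is a sum $a^{[e]}(f)$ of the above kind with $a^{[e]}(f)\Omega=w_e(f)$.

Uniqueness gives the covariance properties, the formula \eqref{eq:components}, and its analogue for $a_t$. Since $[P,a^{[e]}(f)]=ia^{[e]}(f')$, all iterated commutators of $a^{[e]}(f)$ with $P$ are form-bounded by one fixed power of $P+1$. So $a^{[e]}(f)$ is given by a continuous operator on $\HH^\infty$, and the same holds for $a(f)$.

\step{Step 2: all fields.}
By \eqref{eq:localform} and Proposition~\ref{prop:linear}, Step~1 applies to $a=\omega$. Since $\HH^\infty$ is a form core for $\Theta(G)$, the resulting operator on $\HH^\infty$ is a restriction of the self-adjoint operator $\Theta(G)$. Thus $\HH^\infty$ embeds continuously in $\Dom|\Theta(G)|^m$ for all $m$. By \eqref{eq:local}, Step~1 now applies to every $a$.

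Finally, by \eqref{eq:approx}, an operator $a^{[e]}(f)$ with $\supp f\subset(y_1,y_2)$ is approximated on $\HH^\infty$, together with its adjoint, by elements of $\mathcal N_{y_1}\cap\mathcal N_{y_2}'$. This gives locality.
\end{proof}

In the coordinate $y$, the operator $K$ generates the flow of $\rho^{-1}\partial_y$. We show next that the stress tensor generates this flow on the new fields as well.

\begin{lem}\label{lem:Ward}
Let $w$ be one of the fields $a^{[e]}$. Let $f,g$ be real test functions supported in the range of $y$, with $g=1/\rho$ near $\supp f$. Then $[\Theta(g),w(f)]\Omega=[K,w(f)]\Omega$.
\end{lem}

\begin{proof}
The vector $\eta=[K-\Theta(g),w(f)]\Omega$ does not depend on $g$, by locality. Let $A\in\mathfrak B$. Choose $g=1/\rho$ near an interval $[y_1,y_2]$ whose interior contains the supports of $f$ and $A$. Then $K-\Theta(g)$ commutes with $A^*$. Approximating $w(f)$ by $X_k\in\mathcal N_{y_1}\cap\mathcal N_{y_2}'$, we get
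\[
\langle A^*\Omega,\eta\rangle=\lim_k\bigl(\langle(AX_k)^*\Omega,\Theta(g)\Omega\rangle-\langle\Theta(g)\Omega,AX_k\Omega\rangle\bigr).
\]
It thus suffices to show that $\im\langle\Theta(g)\Omega,\cdot\rangle$ vanishes on $\mathcal S_{y_1}\cap\mathcal S'_{y_2}$.

By \eqref{eq:vector}, $\Theta(g)\Omega$ is the sum of a vector in $\overline{\mathcal Z_{\rm sa}\Omega}$ and two vectors of the form $\psi_\chi$, with $\chi=\rho g$ and $\chi=g'$. The first vector does not contribute, since $\mathcal Z$ is central. Both functions $\chi$ are constant near $[y_1,y_2]$. Modulo $\mathcal S_{y_1}'+\mathcal S_{y_2}$ we may therefore replace $\chi$ by $\chi_0(\cdot/\lambda)$, where $\chi_0$ takes the same constant value near $0$ and $\lambda$ is large. The resulting vectors tend weakly to zero.
\end{proof}

\section{Construction of a current extension}\label{sec:W}

\begin{thm}\label{thm:step}
In each case there is a current extension $\iota:V\to W$ with $W$ tempered, such that
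\[
\mathfrak z(W)\ne0\quad\text{in Case G},\qquad c(W)\le\underline c(V)\quad\text{in Case T}.
\]
\end{thm}

\begin{proof}
By translation covariance and the energy bounds, the pointlike value $w(0)$ of each component field is a form bounded by a power of $P+1$. The algebra $\mathcal Z$ commutes with these forms and with $U$ and $D$. We disintegrate $\HH$ over $\mathcal Z$. Since $\ker P=\overline{\mathcal Z\Omega}$, almost every fiber has $\ker P=\C\Omega$ and carries fields satisfying \eqref{eq:fields}, Proposition~\ref{prop:components} and Lemma~\ref{lem:Ward}. We pass to such a fiber.

The field $\omega^{[0]}$ is now a real constant $\mu$. It equals $-2\pi\mathbf e$ in Case G and $c(V)/24-2\pi\mathbf e$ in Case T. By \eqref{eq:e}, we may assume that
\begin{equation}\label{eq:mu}
\mu<0\quad\text{in Case G},\qquad 24\mu\ge c(V)-\underline c(V)\quad\text{in Case T}.
\end{equation}
Put $J=\omega^{[1]}$ and $\nu=\omega^{[2]}$. For real $a\in V_d$ put $\iota(a)=a^{[d]}$, and extend linearly.

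\step{Step 1: the vertex algebra.}
Let $w_1,\dots,w_p$ be among $J$ and the Hermitian fields $\iota(a)$. Their commutators are supported on the diagonal and have finite order. For suitable even exponents $N_{rs}$, depending only on the pair of fields, the vector-valued distribution
\[
\prod_{r<s}(y_r-y_s)^{N_{rs}}\,w_1(y_1)\cdots w_p(y_p)\Omega
\]
is therefore unchanged when the fields are permuted. It has positive frequency in the variable of the last field, hence in every variable. So it is the boundary value of a holomorphic $\HH$-valued function on the product of upper half-planes.

Let $W\subset\HH$ be the span of the Taylor coefficients of all these functions at $(i,\dots,i)$. For $u\in W$, the function $w(z)u=e^{izP}w(0)e^{-izP}u$, $0<\im z<1$, continues meromorphically. Its Laurent coefficients at $z=i$ lie in $W$. This defines mutually local fields on $W$, with vacuum $\Omega$ and translation operator $T=iP$. By the existence theorem \cite[Theorem~4.5]{Kac}, $W$ is a vertex algebra generated by $J$ and the $\iota(a)$. The two orderings of $w_1w_2\Omega$ are boundary values of one meromorphic function. Hence their difference is given by its polar part, that is, by the formula \eqref{eq:fields} for $W$.

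Grade the monomials in the usual way. By dilation covariance, a monomial of degree $e$ has the form $k^ee^{-k}\kappa$ in \eqref{eq:model}, plus a multiple of $\Omega$ if $e=0$. Square integrability gives $W=\C\one\oplus\bigoplus_{e\ge1}W_e$. Let $\pi_0:W\to\C$ be the coefficient of $\one$.

The Wightman functions are symmetric rational functions, and they are real because the fields are Hermitian. So the Gram matrix of the monomials of a fixed degree is real. Hence there is an antilinear involution $\theta$ of $W$ fixing the Hermitian generators. For $u\in W_e$, evaluation of the two-point function at $(-i,i)$ gives
\begin{equation}\label{eq:positive}
(-1)^e\pi_0\bigl((\theta u)_{(2e-1)}u\bigr)=4^e\|u\|_{\HH}^2 .
\end{equation}

\step{Step 2: $\iota$ is a homomorphism.}
The fields $a_t$ satisfy \eqref{eq:fields}, and $a_t\to\iota(a)$ as $\rho_t\to0$. Thus $\iota$ preserves $\one$, $T$ and the products $a_{(j)}b$ with $j\ge0$. In a connected graded vertex algebra, vacuum correlation functions of vectors of positive degree vanish at infinity in each variable. They are therefore determined recursively by these products, and so $\iota$ preserves them. By \eqref{eq:positive}, the vector $\iota(a)_{(j)}\iota(b)-\iota(a_{(j)}b)$ has norm zero for every $j\in\Z$.

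\step{Step 3: the relations of $\nu$ and $J$.}
Let $w$ be a generator of degree $e$. We have $\omega(g)=\nu(g)+J(\rho g)+\mu\int\rho^2g$.

In Case G, Lemma~\ref{lem:Ward} says that $\nu_{(0)}w+J_{(0)}w=Tw$. Separating degrees gives $\nu_{(0)}w=Tw$ and $J_{(0)}w=0$.

In Case T it says that
\[
(\nu_{(0)}w-Tw)(yf)\,\Omega+(\nu_{(1)}w+J_{(0)}w-ew)(f)\,\Omega=0
\]
for all $f$ supported in $(0,\infty)$. By translation covariance both terms vanish. For $w=\iota(a)$ we have $\nu_{(1)}w=ew$ by Step~2, so $J_{(0)}w=0$. Also $J_{(0)}J=0$ by skew symmetry.

In both cases, then, $\nu_{(0)}=T$ and $J_{(0)}=0$ on $W$.

Now insert $\omega_t=\nu+\rho_tJ+\mu\rho_t^2$ in the Virasoro relation
\[
[\omega_t(f),\omega_t(g)]=2\pi i\Bigl(\omega_t(f'g-fg')+\frac{c(V)}{12}\int f'''g\Bigr).
\]
The terms of degree one give $\nu_{(1)}J=J$. Hence $\nu$ is a conformal vector of $W$ which induces its grading. The scalar terms give
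\[
\pi_0(J_{(1)}J)\int(\rho_tf)'\rho_tg+\frac{\pi_0(\nu_{(2)}J)}2\int\rho_t(f''g-fg'')=\mu\int\rho_t^2(f'g-fg').
\]
We have $\rho_t'=0$ in Case G and $\rho_t'=-\rho_t^2$ in Case T. Integration by parts yields
\begin{equation}\label{eq:muJ}
2\mu=\begin{cases}\pi_0(J_{(1)}J)&\text{in Case G},\\ \pi_0(J_{(1)}J+\nu_{(2)}J)&\text{in Case T}.\end{cases}
\end{equation}

\step{Step 4: $W_1$ is finite-dimensional.}
By \eqref{eq:positive}, $(x|x')=-\pi_0((\theta x)_{(1)}x')$ is a scalar product on $W_1$. It is invariant under the real part of the Lie algebra $W_1$. Applying \eqref{eq:positive} to $x_{(-1)}x$ gives $\|[\theta x,x]\|^2\le2\|x\|^4$. So the bracket is bounded, and the completion of the real part is a Hilbert--Lie algebra with invariant scalar product.

By Schue's theorem \cite{Schue}, this completion is an orthogonal sum of its center and of simple ideals. Each simple ideal is finite-dimensional or is an algebra of skew-adjoint Hilbert--Schmidt operators. If $\dim W_1=\infty$, the completion therefore has abelian subalgebras of every finite dimension $p$. We can then find real orthonormal $x_1,\dots,x_p\in W_1$ with arbitrarily small brackets.

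Put $v=-\frac12\sum(x_r)_{(-1)}x_r$. Then $\pi_0(\nu_{(3)}v)=p/2$, while $\pi_0(v_{(3)}v)$ is arbitrarily close to $p/2$. The Cauchy--Schwarz inequality for \eqref{eq:positive} gives $p\le c(V)$, a contradiction.

\step{Step 5: the unitary conformal vector.}
There is now a real $Q\in W_1$ with $\pi_0(\nu_{(2)}x)=2(Q|x)$ for all $x\in W_1$. Put $\omega^W=\nu-TQ$, with modes $L_m^W$. Then $L_1^WW_1=0$, and $L^W_0=\nu_{(1)}+Q_{(0)}$.

We claim that $Q_{(0)}=0$. This derivation kills $\omega^W$, so it commutes with $L_1^W$. It is skew for the form $\langle u,v\rangle_e=\pi_0(u_{(2e-1)}v)$, which is definite on the real part of $W_e$. Suppose that $e$ is minimal with $Q_{(0)}W_e\ne0$, and choose a real $u_0\in W_e$ with $u=Q_{(0)}u_0\ne0$. By minimality, $L_1^W$ kills $u$ and $v=Q_{(0)}u$. The identity $\pi_0L_1^WY(u,z)v=0$ then gives $\langle L_0^Wu,v\rangle_e=e\langle u,v\rangle_e$, that is, $\langle v,v\rangle_e=0$. Hence $v=0$ and $\langle u,u\rangle_e=-\langle u_0,v\rangle_e=0$, a contradiction.

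Thus $\omega^W$ is a conformal vector for the same grading. Since $L_1^WW_1=0$, the algebra $W$ has an invariant bilinear form \cite{Li94} and is spanned by translates of quasi-primary vectors. By \eqref{eq:positive}, $W$ is a unitary conformal vertex algebra.

\step{Step 6: $W$ is tempered.}
Let $w$ be a generator of degree $e$. Its energy bound and dilation covariance give
\begin{equation}\label{eq:scaled}
\|(1+P/n)^{-m}w(y)(1+P/n)^{-m}\|\le Cn^e\qquad(y\in\R).
\end{equation}
The correlation functions of $W$ are M\"obius invariant for $\omega^W$. Hence the Cayley transform $\zeta=(1+iy)/(1-iy)$ identifies the scalar product of $\HH$ on $W$ with the unitary one, by a map preserving each $W_{\le n}$. It carries $P$ to $L_0^W+\frac12(L_1^W+L^W_{-1})$. Up to a rotation and a nonzero scalar, it carries $w(y)$ to
\[
Y\bigl(e^{\frac12(1+iy)L_1^W}w,1\bigr).
\]
The operator $(1+P/n)^m$ is bounded on $W_{\le n}$ uniformly in $n$. Apply \eqref{eq:scaled} for $e+1$ values of $y$ and invert a Vandermonde matrix. This gives $N_n(w)=O(n^e)$. By Lemma~\ref{lem:products}, $W$ is tempered. By Corollary~\ref{cor:finite}, it is a unitary VOA. Since $J,Q\in\mathfrak z(W)$, the map $\iota$ is a current extension.

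\step{Step 7: the two conclusions.}
In Case G, \eqref{eq:mu} and \eqref{eq:muJ} give $\|J\|^2=-2\mu>0$, so $\mathfrak z(W)\ne0$.

In Case T they give
\[
c(V)-\underline c(V)\le24\mu=12\|Q\|^2-12\|J-Q\|^2\le12\|Q\|^2 .
\]
By \eqref{eq:charge}, this says that $c(W)\le\underline c(V)$.
\end{proof}

\section{Equality of growth and completion of the proof}\label{sec:completion}

\begin{prop}\label{prop:realization}
Every tempered unitary VOA has a realization.
\end{prop}

\begin{proof}
We use induction on the integer part of $c(V)$. If $V$ is $C_2$-cofinite, the identity map is a realization. Otherwise Case G gives a tempered current extension $W$ with $\mathfrak z(W)\ne0$. Then $W=M_1(1)\otimes W'$, where $W'$ is tempered and $0\le c(W')\le c(V)-1$ by \eqref{eq:charge}. A realization of $W'$ gives one of $W$, and Lemma~\ref{lem:compose} gives one of $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
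By Proposition~\ref{prop:tempered}, $V$ is tempered. Proposition~\ref{prop:realization} and \eqref{eq:upper} show that $\overline c(V)<\infty$. So Case T applies and gives a tempered current extension $V\to W$ with $c(W)\le\underline c(V)$.

Choose a realization $W\to M_r(1)\otimes B$. By Lemma~\ref{lem:compose}, the composite is a realization of $V$. Applying \eqref{eq:upper} to $V$ and to $W$, we find
\[
\overline c(V)\le r+c(B)\le c(W)\le\underline c(V).
\]
Hence the limit \eqref{eq:ceff} exists and equals $r+c(B)$. By Theorem~\ref{thm:DRXZ}, $B$ is strongly rational, so this number is rational. The formula for $c(V)$ is \eqref{eq:charge}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
The algebra $M_r(1)\otimes B$ is a unitary conformal subalgebra of the strongly rational unitary VOA $V_{L_2}^{\otimes r}\otimes B$, whose central charge is $\ceff(V)$. If $\ceff(V)=c(V)$, then $Q=0$. In that case $\iota$ preserves the conformal vector and $\theta$, so it is unitary.

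Conversely, a strongly rational unitary VOA is strongly finitely generated. It has $\ceff=c$ by modular invariance, Theorem~\ref{thm:DRXZ}, and the nonvanishing of the vacuum entry of its $S$-matrix \cite{Huang}.
\end{proof}

\subsection{Classification below effective central charge \texorpdfstring{$3/2$}{3/2}}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Take the realization constructed in the proof of Theorem~\ref{thm:main}. We have $\mathfrak z(B)=0$, because a $C_2$-cofinite algebra has no Heisenberg tensor factor. So if $r=0$, then $\iota(V)=B$. Otherwise $r=1$ and $c(B)<1/2$. By the Friedan--Qiu--Shenker theorem $c(B)=0$, so $B=\C$ and $V\subset M(1)$.

Suppose that $Q\ne0$, so that $c=c(V)>1$. Comparing characters shows that $M(1)$, as a module for $\iota(\omega)$, has exactly two composition factors, $L(c,0)$ and $L(c,1)$. Thus $V$ is $L(c,0)$ or $M(1)$. The second possibility is excluded: $\iota(\omega)_{(2)}Q\ne0$, whereas $L_1V_1=0$ by unitarity.

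Suppose that $Q=0$. Write $V_{L_2}=\bigoplus_mE_m\otimes L(1,m^2)$, where $E_m$ is the $SL_2(\C)$-module of dimension $2m+1$. Then $M(1)=\bigoplus_mE_m^0\otimes L(1,m^2)$, where $E_m^0$ is the zero-weight line. Hence $V$ is the sum over some set of indices $m$. For $|s-t|\le m\le s+t$, the Clebsch--Gordan projection of $E_s^0\otimes E_t^0$ to $E_m$ is nonzero exactly when $s+t+m$ is even. By Xu's channel separation \cite[Proposition~3.1]{Xu1}, each such $m$ belongs to the index set as soon as $s$ and $t$ do. The index set is therefore $\{0\}$, $2\Z_{\ge0}$ or $\Z_{\ge0}$. These give $L(1,0)$, $M(1)^+$ and $M(1)$.
\end{proof}

The bound $3/2$ is sharp, as $M(1)\otimes L(\frac12,0)$ shows.

Combining Corollary~\ref{cor:small} with \cite{GR,Xu2} gives the full list of tempered unitary VOAs with $\ceff=1$, with no assumption on $c$. It consists of the rank-one lattice algebras $V_L$ and $V_L^+$, the three polyhedral orbifolds of $V_{L_2}$, the algebras $M(1)$ and $M(1)^+$, and the Virasoro algebras $L(c,0)$ with $c\ge1$.

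\subsection{Concluding remark on classification beyond \texorpdfstring{$c=1$}{c=1}}

Theorem~\ref{thm:main} shows that dropping rationality creates no new growth rates, and it places every algebra considered here inside a rational one of the same size. It does not classify the strongly rational algebras with $c>1$. We have also not proved that every unitary VOA is tempered, and our use of positivity gives no information about non-unitary algebras.

\end{document}
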